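\documentclass[10pt]{article}

\usepackage{amsthm,amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{hyperref}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\mm}{m\otimes m}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cJ}{\mathcal{J}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\id}{id}

\newtheorem{mainprop}{Proposition}
\renewcommand{\themainprop}{\Alph{mainprop}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\title{On the self-joinings of translation flows with a Salem stretch factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

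\begin{document}
\maketitle

\begin{abstract}
Let $f$ be a pseudo-Anosov map with orientable foliations, and let $\varphi$ be the translation flow along its unstable foliation. This flow is never mixing, and it is weakly mixing unless the stretch factor of $f$ is a Pisot number. Much less is known about its joinings, factors and rigidity.

In this paper we determine the self-joinings of $\varphi$ when the stretch factor is a Salem number, of any degree, and the surface is primitive. We show that the only ergodic ones are the product measure and the time shifts of the diagonal. Consequently, the flow is prime, mildly mixing and commutes only with its own elements. On a surface which is not primitive, it is a finite extension of a flow with these properties.
\end{abstract}

\section{Introduction and main result} \label{sec:intro}

Translation flows on surfaces are among the basic examples of dynamical systems of zero entropy. Their individual orbits are well understood, but little is known about how two orbits can be placed relative to each other. Such information is carried by the \emph{self-joinings} of a flow $\varphi$ on a probability space $(X,m)$, that is, the $\varphi\times\varphi$-invariant measures on $X\times X$ with both marginals equal to $m$. The obvious ones are $\mm$ and the images $\Delta_t$ of $m$ under $x\mapsto(x,\varphi_tx)$. If no other self-joining is ergodic, the flow is said to have (two-fold) \emph{minimal self-joinings}.

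We study self-similar flows. Let $X$ be a compact Riemann surface of genus $g\geq2$ with a holomorphic $1$-form $\omega$, whose area measure $m$ has total mass $1$. Suppose that $f\colon X\to X$ is an affine homeomorphism with derivative
$$ D=\begin{bmatrix}\lambda&0\\0&\lambda^{-1}\end{bmatrix},\qquad\lambda>1. $$
Up to squaring, every pseudo-Anosov map with orientable foliations has this form. The horizontal flow $\varphi$ satisfies $f\varphi_t=\varphi_{\lambda t}f$, and is thus a flat analogue of the horocycle flow. The joinings of the latter were classified by Ratner \cite{Ratner}, which leads to the following problem.

\begin{problem} \label{prob}
Assume that $\varphi$ is weakly mixing. What are its ergodic self-joinings? In particular, can $\varphi$ be rigid, and when is it prime?
\end{problem}

Here a flow is \emph{rigid} if $\varphi_{t_n}\to\id$ in measure for some $t_n\to\infty$. It is \emph{mildly mixing} if it has no nontrivial rigid factor, and \emph{prime} if it has no nontrivial proper factor.

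Questions about joinings and primeness of interval exchanges go back to Veech \cite{Veech1982}. Translation flows are never mixing by a theorem of Katok \cite{Katok}. A typical one in genus at least $2$ is weakly mixing \cite{AvilaForni}, but typical interval exchanges are also rigid \cite{Veech1984}, and Chaika and Eskin \cite{ChaikaEskin} found many exotic self-joinings for almost every exchange of three intervals. On the other hand, minimal self-joinings were established for special exchanges of three intervals by del Junco \cite{delJunco} and by Ferenczi, Holton and Zamboni \cite{FHZ}, and for some substitution tiling flows by Son \cite{Son}. Mildly mixing translation flows and interval exchanges were obtained by Fr\k{a}czek \cite{Fraczek} and Robertson \cite{Robertson}. The usual source of such results is a small shift in time which appears between two nearby orbits, after which they stay close again. In our setting two orbits which pass on different sides of a zero of $\omega$ leave it along different separatrices, so this mechanism is not available.

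For self-similar flows, Solomyak \cite{Solomyak} proved weak mixing whenever $\lambda$ is not a Pisot number. Bufetov and Solomyak \cite{BufetovSolomyak} made this quantitative when $\lambda$ has another conjugate outside the unit circle. The borderline case is that of \emph{Salem numbers}, the algebraic integers $\lambda>1$ whose other conjugates lie in the closed unit disc, with at least one on its boundary. It was studied in \cite{BBH,Marshall,MarshallSolomyak} from the point of view of ergodic sums and spectral measures. Concerning rigidity, Bruin, Karpel, Oprocha and Radinger \cite[Section 6]{BKOR} asked whether a rigid primitive substitution shift must have a Pisot leading eigenvalue. A recent non-rigidity criterion of Hubert and Skripchenko \cite{HubertSkripchenko} requires a periodic vector of the substitution matrix, and hence an eigenvalue which is a root of unity. We have found no weakly mixing example in the literature for which the joinings in Problem \ref{prob} are determined.

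We solve the problem for Salem numbers and primitive surfaces. The surface $(X,\omega)$ is called \emph{primitive} if $\omega$ is not the pullback of a holomorphic form under a holomorphic map $X\to X'$ of degree greater than $1$.

\begin{theorem} \label{thm:main}
Assume that $\lambda$ is a Salem number and $(X,\omega)$ is primitive. Then every ergodic self-joining of $\varphi$ is equal to $\mm$ or to $\Delta_t$ for some $t\in\R$.
\end{theorem}

\begin{corollary} \label{cor:main}
Assume that $\lambda$ is a Salem number. If $(X,\omega)$ is primitive, then $\varphi$ is prime and mildly mixing, and its measurable centralizer is $\{\varphi_t:t\in\R\}$. In general, $\varphi$ is a finite extension of a flow with minimal self-joinings, and it is not rigid.
\end{corollary}

\begin{remark}
Let $d$ be the degree of $\lambda$. The periods of $\omega$ have rank $d$, so the Riemann--Hurwitz formula shows that primitivity is automatic when $d>g+1$. This covers all Salem examples in genus $2$, which occur on every non-arithmetic Veech surface of that genus (see \cite{BBH,Marshall}). It also covers Leininger's example in genus $5$ with Lehmer's number \cite{Leininger}. We make no claim about stretch factors with a second conjugate outside the unit circle, or about the interval exchanges induced by $\varphi$.
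\end{remark}

The proof examines a pair of orbits at all scales by applying powers of $f\times f$. It rests on three statements.
\begin{enumerate}
\item[(A)] After averaging over scales, any pair of orbits is distributed like a combination of the diagonal and the product measure.
\item[(B)] Pairs of distinct points which differ by a period of $\omega$ become independent at almost all scales.
\item[(C)] For a pair which starts far from the diagonal, the product measure has positive weight in (A).
\end{enumerate}
The Salem property is used to show that only polynomially many relative positions can arise in $n$ steps of the renormalization. We turn this into almost invariance by the entropy method of Avez \cite{Avez}, in a quantitative form similar to that of \cite{BDKY}. The idea that entropy forces invariance along a second foliation is familiar from the work of Ledrappier and Young \cite{LedrappierYoung}. The plaques which record relative positions are a two-dimensional version of the overlaps of \cite{Solomyak}.

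The paper is organized as follows. Section \ref{sec:notation} fixes the notation. In Section \ref{sec:idea} we formulate (A)--(C) and derive the theorem and its corollary from them. Section \ref{sec:basic} collects arithmetic and geometric preliminaries. Sections \ref{sec:entropy} and \ref{sec:both} lead to (A), Section \ref{sec:upper} proves (B), and Section \ref{sec:separation} proves (C).

\section{Notation and terminology} \label{sec:notation}

Unless stated otherwise, $\lambda$ is a Salem number of degree $d$ and $(X,\omega)$ is primitive. The conjugates of $\lambda$ are $\lambda$, $\lambda^{-1}$ and $d-2\geq2$ numbers of modulus $1$. Implied constants may depend on $X$, $f$ and the choices made in this section.

We identify $\C$ with $\R^2$ and write vectors as $v=(v_1,v_2)$. The \emph{holonomy} of a path is the integral of $\omega$ along it. Let $\Sigma$ be the set of zeros of $\omega$, and let $\Lambda\subset\R^2$ be the group of holonomies of classes in $H_1(X,\Sigma;\Z)$. The vertical flow is denoted by $\psi$. On $X\times X$ we put
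$$ F=f\times f,\qquad \Phi_t=\varphi_t\times\varphi_t,\qquad \Psi_t=\psi_t\times\psi_t,\qquad \Delta=\Delta_0, $$
so that $F\Phi_t=\Phi_{\lambda t}F$ and $F\Psi_t=\Psi_{t/\lambda}F$. The image of a measure $\mu$ under a map $T$ is written $T\mu$, and $\|\mu\|$ is the total mass of $|\mu|$. Limits of measures are weak limits. The maps $\Phi_t,\Psi_t$ are continuous outside closed sets which are null for any measure with absolutely continuous marginals. Therefore, asymptotic invariance under these maps passes to limits with such marginals.

We use three known facts; for the first two see \cite{FLP}.
\begin{enumerate}
\item[(F1)] Horizontal segments in $X$ become equidistributed with respect to $m$, uniformly as their length tends to infinity.
\item[(F2)] There is a Markov partition. It consists of finitely many disjoint open rectangles $R_a\subset X\setminus\Sigma$ whose closures cover $X$. The union of their vertical sides is mapped into itself by $f$, and the union of their horizontal sides by $f^{-1}$.
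\item[(F3)] The measure $\mm$ is ergodic for $\Phi$. Indeed, the Markov partition represents $\varphi$ as a self-similar tiling flow with expansion $\lambda$ (see \cite{BufetovSolomyak}), and such a flow is weakly mixing if $\lambda$ is not Pisot \cite{Solomyak}.
\end{enumerate}
A pair $z\in X\times X$ is \emph{regular} if neither coordinate lies on a horizontal leaf which ends at a zero or contains a side of some $R_a$. Regular pairs form a set invariant under $F$ and $\Phi$, which has full measure for every self-joining. For such $z$ we let $\sigma(z,T)$ be the uniform probability measure on $\{\Phi_tz:0\leq t\leq T\}$.

Fix $r_0>0$ such that all essential loops and all saddle connections are longer than $1000\lambda r_0$, and
\begin{equation} \label{eq:r0}
(\mm)\{(x,y):\dist(x,y)>5r_0\}>1/2.
\end{equation}
The ball of radius $10r_0$ around a zero is a flat cone of angle at least $4\pi$, and $\theta$ denotes its rotation by $2\pi$. For $0<r\leq\lambda r_0$ let $\cN_r$ be the set of pairs $z=(x,y)$ joined by a straight segment in $X\setminus\Sigma$ whose holonomy $v$ satisfies $|v_1|,|v_2|<r$. We allow $v=0$. The segment is unique, and we write $v=v(z)$ and $y=x+v$. The set $\cN_r$ is open and $\Delta(\cN_r)=1$. For $z\in\cN_{r_0}$ we have $v(F^{\pm1}z)=D^{\pm1}v(z)$.

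Let $\omega^{(1)},\omega^{(2)}$ be the pullbacks of $\omega$ to $X\times X$. By a \emph{leaf} in $X\times X$ we mean a leaf of the holomorphic foliation $\omega^{(1)}=\omega^{(2)}$ of $(X\times X)\setminus(\Sigma\times\Sigma)$. Thus one travels along a leaf by moving both coordinates in parallel. Each leaf is a translation surface with horizontal flow $\Phi$ and vertical flow $\Psi$. The map $F$ permutes the leaves and preserves their area, which we denote by $|\cdot|$. Near a point of $\Sigma\times\Sigma$ the foliation is given by the level sets of a function $w^l-\zeta^k$, and the zero level has finitely many branches. The finitely many leaves containing such branches are called \emph{singular}. Adding one point to each of these branches makes every leaf a complete, locally compact flat surface with bounded cone angles. Balls in leaves are always taken in this completion, and those of radius $r_0$ have area $\gg1$. A point of a leaf is \emph{marked} if one of its coordinates is in $\Sigma$.

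Finally, choose a zero and a path from it to each $R_a$. Integrating $\omega$ gives charts $\pi_a\colon R_a\to\R^2$. A \emph{plaque} is a nonempty set of the form
$$ P(a,b,\delta)=\{(x,y)\in R_a\times R_b:\pi_b(y)-\pi_a(x)=\delta\}, $$
and $\delta=\delta(P)$ is its \emph{offset}. Offsets are bounded. Each plaque is a rectangle in a leaf, and each leaf is divided into countably many plaques, up to a set of area zero. A plaque is \emph{$\kappa$-large} if both its sides have length at least $\kappa$. A leaf is \emph{integral} if its plaques have offsets in $\Lambda$. For example, the pairs $(x,\theta x)$ with $x$ near a given zero lie in an integral leaf different from the diagonal.

\section{Idea of the proof} \label{sec:idea}

Given $\ell>0$, regular pairs $z_i$ and integers $N_i\to\infty$, we consider the averages over scales
\begin{equation} \label{eq:average}
\frac1{N_i}\sum_{n=0}^{N_i-1}F^n\sigma(z_i,\ell).
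\end{equation}
Our first ingredient describes their limits.

\begin{mainprop} \label{prop:A}
Every limit point of the measures \eqref{eq:average} has the form $\alpha\Delta+(1-\alpha)\mm$ with $0\leq\alpha\leq1$.
\end{mainprop}

On integral leaves the diagonal term disappears.

\begin{mainprop} \label{prop:B}
There is a set $\cJ\subset\N$ of density $1$ with the following property. If $\mu$ is a probability measure on an integral leaf other than the diagonal, absolutely continuous with respect to area, then $F^j\mu\to\mm$ as $j\to\infty$ in $\cJ$.
\end{mainprop}

For arbitrary leaves a weaker statement is enough.

\begin{mainprop} \label{prop:C}
There is $\ell>0$ such that, if the two coordinates of each $z_i$ are at distance at least $4r_0$, then $\Delta$ is not a limit point of the measures \eqref{eq:average}.
\end{mainprop}

We now deduce the main results, using also the elementary Lemmas \ref{lem:periods}, \ref{lem:plaques} and \ref{lem:expansive} below. The task is to pass from the coarse picture at a large scale to correlations at the original scale.

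\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\nu$ be an ergodic self-joining different from all $\Delta_t$. Let $G,H\colon X\to[-1,1]$ be Lipschitz functions with $\int H\,dm=0$. It suffices to show that $I=\int G\otimes H\,d\nu$ vanishes. Fix a small $\varepsilon>0$ and put
$$ I_T(z)=\int G\otimes H\,d\sigma(z,T). $$

\textbf{Step 1:} an orbit segment which is spread over many plaques gives a small correlation.

By grouping the plaques according to $a$, $b$ and a fine partition of the offsets, we find finitely many compact sets $K_h\subset X\times X$ with $(\mm)(K_h)<\varepsilon^4$ such that each plaque lies in one of them. Let $S$ be the set of pairs whose $\Phi$-orbit is defined on $[0,T]$ and spends time less than $\varepsilon^4T$ in each $K_h$. This set is open. By (F3) we can fix $T$ so large that $(\mm)(S)\geq1/2$ and that Lemma \ref{lem:plaques}(d) applies with $\kappa=\varepsilon$. We claim that for all large $j\in\cJ$
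\begin{equation} \label{eq:small}
|I_{\lambda^jT}(F^jz)|\ll\varepsilon\qquad\text{for every regular }z\in S.
\end{equation}

The quantity $I_{\lambda^jT}(F^jz)$ is the mean of $(G\otimes H)\circ F^j$ with respect to $\sigma(z,T)$. Apart from a proportion $O(\varepsilon)$, the orbit segment consists of complete crossings of $\varepsilon$-large plaques. Since $F^j$ contracts vertical segments, the mean over a crossing differs from the mean over its plaque by $O_{G,H}(\lambda^{-j})$. Thus we have to estimate
$$ M=\sum_P\frac{w_P}{|P|}\int_P(G\otimes H)\circ F^j,\qquad\text{where}\quad 0\leq w_P\leq\varepsilon^4,\quad\sum_Pw_P\leq1,\quad|P|\geq\varepsilon^2. $$
Write $P$ as the graph of a translation $y_P$ over a rectangle $X_P\subset X$. The Cauchy--Schwarz inequality in the variable $x$ gives
$$ M^2\leq\sum_{P,P'}\frac{w_Pw_{P'}}{|P||P'|}\int_{X_P\cap X_{P'}}H(f^jy_P(x))\,H(f^jy_{P'}(x))\,dm(x). $$
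The terms with $P=P'$ contribute at most $\sum_Pw_P^2/|P|\leq\varepsilon^2$. In any other nonzero term we have $P=P(a,b,\delta)$ and $P'=P(a,b',\delta')$, and the pairs $(y_P(x),y_{P'}(x))$ fill a subrectangle of $P(b,b',\delta'-\delta)$. This plaque is not in the diagonal. By Lemmas \ref{lem:plaques}(a) and \ref{lem:periods}(b), it lies in an integral leaf and belongs to a finite family depending only on $T$. Hence the integral tends to $0$ along $\cJ$ by Proposition \ref{prop:B}. The convergence is uniform, because the indicator functions of subrectangles of a plaque form a compact subset of $L^1$. This proves \eqref{eq:small}.

\textbf{Step 2:} such segments occur on $\nu$-typical orbits.

On the set of pairs $(x,\varphi_tx)$ the number $t$ is a $\Phi$-invariant function. Since $\nu$ is ergodic and differs from all $\Delta_t$, this set is $\nu$-null. Let $Y_k$ be the set of regular $z$ such that $|I_U(z)-I|\leq\varepsilon$ for all $U\geq k$. By the ergodic theorem, $\nu(Y_k)\to1$. Choose a regular pair $z$, with coordinates on different orbits, whose forward orbit visits every $Y_k$ with frequency $\nu(Y_k)$.

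Lemma \ref{lem:expansive} gives $N_i\to\infty$ such that the pairs $z_i=F^{-N_i}z$ satisfy the assumption of Proposition \ref{prop:C}. With $\ell$ from that proposition, the measures \eqref{eq:average} are equal to
$$ \frac1{N_i}\sum_{j=1}^{N_i}F^{-j}\sigma(z,\lambda^{N_i}\ell). $$
By Propositions \ref{prop:A} and \ref{prop:C}, along a subsequence they converge to a measure which dominates $c\,\mm$ for some $c>0$. Take $k$ with $\nu(Y_k)>1-c/4$, and consider the pairs $(j,t)\in\{1,\dots,N_i\}\times[0,\lambda^{N_i}\ell]$ for large $i$. As $S$ is open, more than a proportion $c/3$ of them satisfy $F^{-j}\Phi_tz\in S$. Less than a proportion $c/4$ satisfy $\Phi_tz\notin Y_k$, and a proportion $o(1)$ satisfy $j\notin\cJ$ or $j\leq\sqrt{N_i}$. Thus for arbitrarily large $j\in\cJ$ there is $z'\in Y_k$ with $F^{-j}z'\in S$. From \eqref{eq:small} we obtain
$$ |I|\leq\varepsilon+|I_{\lambda^jT}(z')|\ll\varepsilon, $$
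and so $I=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
The arguments in the primitive case are standard. The graph of an element of the centralizer carries an ergodic self-joining, so this element is some $\varphi_t$. Thus $t\mapsto\varphi_t$ is a continuous isomorphism of $\R$ onto a Polish group. It is therefore a homeomorphism, and $\varphi$ is not rigid.

Next, decompose the relatively independent joining over a factor into ergodic components. It follows that the conditional expectation onto the factor acts on functions of mean zero as $G\mapsto\int G\circ\varphi_t\,d\tau(t)$, where $\tau$ is a positive measure of mass at most $1$. If the factor is nontrivial, weak mixing implies that $\widehat\tau(\xi)=1$ for uncountably many $\xi$. Then $\tau$ is the unit mass at $0$ and the factor is the whole system. Hence $\varphi$ is prime and, not being rigid, mildly mixing.

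In general, $X$ is a finite translation cover of a primitive surface whose Veech group contains that of $X$ (see \cite[Section 2]{McMullen2006} and \cite[Section 2]{Moller}). This surface is not a torus, since $d>2$, so the above applies to it. Finally, rigidity would pass to this factor.
\end{proof}

\section{Basic properties of periods and leaves} \label{sec:basic}

\subsection{Periods and plaques}

The group $\Lambda$ is not discrete in the plane. It becomes discrete once we record the conjugates on the unit circle.

\begin{lemma} \label{lem:periods}
There is a homomorphism $\eta\mapsto\eta^*$ from $\Lambda$ to $\R^{d-2}$ such that:
\begin{enumerate}
\item[(a)] $|(D\eta)^*|=|\eta^*|$;
\item[(b)] the vectors $(\eta,\eta^*)$ form a discrete subgroup of $\R^d$;
\item[(c)] $|\eta_1\eta_2|\,|\eta^*|^{d-2}\gg1$ for $\eta\neq0$;
\item[(d)] if $\eta$ is the holonomy of a loop, or of a path between zeros, of length at most $A$, then $|\eta^*|\ll1+A$.
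\end{enumerate}
\end{lemma}
\begin{proof}
The minimal polynomial of $\lambda$ annihilates $D$. Hence $\Lambda\otimes\Q$ is a vector space over $\Q(\lambda)$, on which $\lambda$ acts as $D$. Its dimension is the multiplicity of $\lambda$ as an eigenvalue on $\Lambda\otimes\R$, which is a quotient of $H_1(X,\Sigma;\R)$. The stretch factor is a simple eigenvalue of $f$ on $H_1(X;\R)$ \cite[Section 5]{McMullen2003}, and the relative part only adds roots of unity. Therefore the dimension is $1$.

Fix a nonzero $e\in\Lambda$. Every $\eta\in\Lambda$ can be written as
$$ \eta=Q(D)e=\bigl(Q(\lambda)e_1,\,Q(\lambda^{-1})e_2\bigr), $$
where $Q$ is a rational polynomial of degree less than $d$ with bounded denominators. We have $e_1e_2\neq0$, since $\Lambda$ spans $\R^2$. Let $\eta^*\in\C^{(d-2)/2}$ list the values of $Q$ at the conjugates of $\lambda$ in the upper half-plane. Then (a) is clear and (b) is the discreteness of the Minkowski embedding. Part (c) holds because the norm of $Q(\lambda)$ is a nonzero rational number with bounded denominator. For (d), note that $\eta^*$ depends linearly on the homology class of the path, and this class has norm $O(1+A)$.
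\end{proof}

\begin{lemma} \label{lem:plaques}
Let $P,P'$ be plaques and let $n\geq0$.
\begin{enumerate}
\item[(a)] If $P,P'$ are joined by a path of length at most $A$ in a leaf, then $\eta=\delta(P')-\delta(P)$ lies in $\Lambda$ and $|\eta^*|\ll1+A$.
\item[(b)] If $F^nP$ meets $P'$, then $\eta=\delta(P')-D^n\delta(P)$ lies in $\Lambda$ and $|\eta^*|\ll1+n$. In particular, $F^nP$ meets $O((1+n)^{d-2})$ plaques.
\item[(c)] The set $F^nP\cap P'$ is a union of horizontal segments crossing $P'$ completely, and $P\cap F^{-n}P'$ is a union of vertical segments crossing $P$ completely.
\item[(d)] Let $\kappa>0$ and let $T$ be large in terms of $\kappa$. For every regular $z$, all but a proportion $O(\kappa)$ of the segment $\{\Phi_tz:0\leq t\leq T\}$ consists of complete crossings of $\kappa$-large plaques.
\end{enumerate}
\end{lemma}
\begin{proof}
In (a), let the path go from $(x,y)\in R_a\times R_b$ to $(x',y')\in R_{a'}\times R_{b'}$, and let $e$ be the common holonomy of its two projections. Then $\pi_a(x)+e-\pi_{a'}(x')$ and $\pi_b(y)+e-\pi_{b'}(y')$ are holonomies of loops of length at most $A+O(1)$. Their difference is $\eta$.

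On each of the finitely many components of $R_a\cap f^{-1}R_{a'}$, the function $\pi_{a'}\circ f-D\pi_a$ is a constant belonging to $\Lambda$. Hence one application of $F$ replaces an offset $\delta$ by $D\delta+e$, with $e$ in a fixed finite subset of $\Lambda$. Now (b) follows from Lemma \ref{lem:periods}(a),(b) and the boundedness of offsets.

By (F2), on a vertical side of $F^nP$ one of the two coordinates lies on a vertical side of the Markov partition. A horizontal segment inside $P'$ therefore cannot leave $F^nP$. This gives the first half of (c), and the second half is symmetric.

Finally, let $\kappa$ be smaller than all sides of the rectangles $R_a$. If a plaque is not $\kappa$-large, then the first coordinate of each of its points is within $\kappa$ of the boundary of the partition. Thus (d) follows from (F1).
\end{proof}

\subsection{The diagonal}

The next lemma is the only place where primitivity enters. Its proof uses the quotient of the Jacobian from M\"oller's construction of the primitive surface \cite{Moller}.

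\begin{lemma} \label{lem:finite}
The diagonal is the only leaf of finite area.
\end{lemma}
\begin{proof}
Let $L$ have finite area. Consider a product of two balls of radius $r_0$, and the product of the concentric balls of radius $2r_0$. Each component of $L$ in the larger set which meets the smaller one has area $\gg1$, so there are finitely many such components. Hence the closure of $L$ is a compact analytic curve. Its normalization $Y$ has two nonconstant holomorphic maps $p_1,p_2\colon Y\to X$ with $p_1^*\omega=p_2^*\omega$.

Let $B$ be the quotient of $\Jac X$ by the image of $(p_1)_*-(p_2)_*\colon\Jac Y\to\Jac X$, and let $\iota\colon X\to B$ be induced by an Abel--Jacobi map. The form $\omega$ vanishes on that image, so it is the pullback under $\iota$ of an invariant form on $B$. By primitivity, $\iota$ is the normalization of the curve $\iota(X)$. Moreover, $\iota\circ p_1-\iota\circ p_2$ is constant. Translation by this constant preserves $\iota(X)$, and so lifts to an automorphism $h$ of $X$ with $h^*\omega=\omega$ and $p_1=h\circ p_2$. As $g\geq2$, it has finite order, and $\omega$ descends to $X/\langle h\rangle$. Primitivity gives $h=\id$, that is, $p_1=p_2$.
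\end{proof}

We also need a familiar form of expansivity.

\begin{lemma} \label{lem:expansive}
If $(x,y)$ is regular and $x,y$ lie on different orbits of $\varphi$, then $\dist(f^{-n}x,f^{-n}y)\geq4r_0$ for infinitely many $n\geq0$.
\end{lemma}
\begin{proof}
Otherwise, for all large $n$ the shortest path $c_n$ from $f^{-n}x$ to $f^{-n}y$ is shorter than $4r_0$. Affine maps preserve local geodesics, and a homotopy class of paths contains only one local geodesic. By the choice of $r_0$ we get $c_{n+1}=f^{-1}c_n$. The vertical variation of $c_n$ is thus bounded and is multiplied by $\lambda$ at each step, so it is zero. Hence $c_n$ is horizontal. It avoids $\Sigma$ by regularity, which is a contradiction.
\end{proof}

\section{Entropy and almost invariance} \label{sec:entropy}

The image of a plaque under $F^n$ is a long and thin horizontal strip. We now show that, for most $n$, a slight thickening of this strip is almost invariant in the vertical direction as well. For an absolutely continuous probability measure $\rho$ on a leaf put
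$$ \gamma(\rho)=\sup_{|t|\leq1}\bigl(\|\Phi_t\rho-\rho\|+\|\Psi_t\rho-\rho\|\bigr). $$

\begin{lemma} \label{lem:entropy}
Let $\mu_0$ be the normalized area on a $\kappa$-large plaque, and let $\mu_n=F^n\mu_0$. For all large $N$ there are probability measures $\rho_0,\dots,\rho_N$, each absolutely continuous on a leaf, such that:
\begin{enumerate}
\item[(a)] $\rho_n$ is obtained from $\mu_n$ by moving mass along orbits of $\Psi$ for times at most $1/N$;
\item[(b)] $\displaystyle\frac1N\sum_{n=0}^N\gamma(\rho_n)\ll_\kappa\frac{\log N}{\sqrt N}$.
\end{enumerate}
\end{lemma}
\begin{proof}
We identify measures on a leaf with their densities. Let $\bar\mu_n$ be obtained by averaging $\mu_n$ over each plaque, and define
$$ h_n=-\int\bar\mu_n\log\bar\mu_n. $$
By Lemma \ref{lem:plaques}(c), the density $\mu_n$ is constant along horizontal segments in each plaque. Thus $\mu_n$ and $\bar\mu_n$ differ only by a vertical rearrangement inside plaques. The second half of the same statement shows that $F^k\bar\mu_n$ and $F^k\mu_n$ give equal mass to each plaque. In other words, $\bar\mu_{n+k}$ is the plaque average of $F^k\bar\mu_n$. Since $F$ preserves area, Pinsker's inequality yields
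\begin{equation} \label{eq:pinsker}
h_{n+k}-h_n=\int F^k\bar\mu_n\,\log\frac{F^k\bar\mu_n}{\bar\mu_{n+k}}\geq\frac12\|F^k\bar\mu_n-\bar\mu_{n+k}\|^2.
\end{equation}

For $n\leq2N$ the density $\bar\mu_n$ is at most $\kappa^{-2}$. By Lemma \ref{lem:plaques}(b), it is supported on $O(N^{d-2})$ plaques. Consequently,
\begin{equation} \label{eq:polynomial}
0\leq h_n-h_0\ll_\kappa\log N,\qquad \|\Phi_t\bar\mu_n-\bar\mu_n\|+\|\Psi_t\bar\mu_n-\bar\mu_n\|\ll_\kappa|t|N^{d-2}.
\end{equation}

Let $k$ be the least integer with $\lambda^k\geq N^d$. Put $\rho_n=\mu_n$ for $n<k$ and $\rho_n=F^k\bar\mu_{n-k}$ for $n\geq k$. Property (a) holds because $F^k$ contracts vertical segments by $\lambda^{-k}$. Now let $k\leq n\leq N$ and $|t|\leq1$. We have $\Phi_tF^k=F^k\Phi_{t\lambda^{-k}}$ and $\Psi_tF^{-k}=F^{-k}\Psi_{t\lambda^{-k}}$. Writing $\rho_n'=F^{-k}\bar\mu_{n+k}$, we get from \eqref{eq:polynomial} that
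$$ \|\Phi_t\rho_n-\rho_n\|+\|\Psi_t\rho_n'-\rho_n'\|\ll_\kappa N^{-2}. $$
At the same time, \eqref{eq:pinsker} gives $\|\rho_n-\rho_n'\|^2\leq2(h_{n+k}-h_{n-k})$. Therefore
$$ \gamma(\rho_n)\ll_\kappa N^{-2}+\sqrt{h_{n+k}-h_{n-k}}. $$
The sequence $h_n$ is nondecreasing, so
$$ \sum_{n=k}^N(h_{n+k}-h_{n-k})\leq2k(h_{N+k}-h_0)\ll_\kappa(\log N)^2. $$
Part (b) follows by the Cauchy--Schwarz inequality, since the terms with $n<k$ add up to $O(\log N)$.
\end{proof}

\section{Measures invariant under both flows} \label{sec:both}

The horizontal and vertical flows fail to commute near the zeros. This makes simultaneous invariance under $\Phi$ and $\Psi$ very restrictive.

\begin{lemma} \label{lem:both}
A self-joining $\nu$ of $\varphi$ which is also $\Psi$-invariant has the form $\alpha\Delta+(1-\alpha)\mm$ with $0\leq\alpha\leq1$.
\end{lemma}
\begin{proof}
The restriction of $\nu$ to any leaf is locally translation invariant, and hence a constant multiple of area. By Lemma \ref{lem:finite} we can write $\nu=\alpha\Delta+\nu'$, where $\nu'$ vanishes on every leaf. The measure $\nu'$ is invariant under both flows and has marginals $(1-\alpha)m$.

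Let $q\in\Sigma$ and let $U$ be the ball of radius $r_0$ around $q$. We claim that $\id\times\theta$ preserves $\nu'$ on $X\times U$. Take an unmarked point $(x,y)\in X\times U$ which is not on a singular leaf. Choose a path from $y$ to $q$ in $U$ such that the parallel path from $x$ avoids $\Sigma$ before its endpoint $x_0$. Then $x_0\notin\Sigma$, because the leaf is not singular. Follow both paths almost to the end, make one small turn by $2\pi$ around $x_0$ and $q$, and return along the same planar route. The first coordinate comes back to $x$, while the second arrives at $\theta y$. We may replace this planar loop by a nearby one made of horizontal and vertical segments. The corresponding composition of maps $\Phi_t$ and $\Psi_t$ preserves $\nu'$ and agrees with $\id\times\theta$ near $(x,y)$. Countably many such neighborhoods cover $\nu'$-almost all of $X\times U$, and the claim follows.

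For $|s|,|t|\leq r_0/10$ the commutator $c=\varphi_{-t}\psi_{-s}\varphi_t\psi_s$ is invertible modulo null sets. It is the identity outside the balls $U$, and is piecewise a power of $\theta$ inside them. Thus $\id\times c$ preserves $\nu'$, which means that $(\id\times\varphi_t\psi_s)\nu'=(\id\times\psi_s\varphi_t)\nu'$. Applying $\varphi_t\times\id$, we get
$$ \Phi_t(\id\times\psi_s)\nu'=(\id\times\psi_s)\Phi_t\nu'=(\id\times\psi_s)\nu'. $$
Hence, for small $\varepsilon>0$, the measure
$$ \frac1{\varepsilon^2}\int_0^\varepsilon\!\!\int_0^\varepsilon(\id\times\varphi_u\psi_s)\nu'\,du\,ds $$
is $\Phi$-invariant. It is absolutely continuous with respect to $\mm$, so it equals $(1-\alpha)\mm$ by (F3). As $\varepsilon\to0$, it converges to $\nu'$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:A}]
Let $\nu$ be a limit point. Since $F^n\sigma(z_i,\ell)=\sigma(F^nz_i,\lambda^n\ell)$, it is a self-joining by (F1). Fix $\kappa>0$. By Lemma \ref{lem:plaques}(d), there is $n_0$, independent of $i$, such that all but $O(\kappa)$ of the mass of $F^{n_0}\sigma(z_i,\ell)$ lies on complete crossings of $\kappa$-large plaques. Discard the rest. Along a subsequence, the averages of the remaining parts converge to a measure $\nu_\kappa\leq\nu$ with $\|\nu-\nu_\kappa\|\ll\kappa$.

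Spreading each crossing vertically over its plaque does not change this limit, because $F$ contracts vertical segments. By Lemma \ref{lem:entropy}(a), we may then replace the images of each plaque by the measures $\rho_n$. The bound in Lemma \ref{lem:entropy}(b) is uniform over $\kappa$-large plaques, so $\nu_\kappa$ is $\Psi$-invariant. Letting $\kappa\to0$, we see that $\nu$ is $\Psi$-invariant, and Lemma \ref{lem:both} applies.
\end{proof}

\section{Upper bound on the mass near the diagonal} \label{sec:upper}

A leaf which comes within distance $r$ of the diagonal contains an almost complete copy of $X$, attached to the rest by necks of size about $r$. We show that an almost invariant measure cannot concentrate on these copies, because much larger regions lie behind the necks.

\begin{lemma} \label{lem:neck}
Let $r$ be sufficiently small and let $\rho$ be an absolutely continuous probability measure on a leaf $L$. Then
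$$ \rho\{(x,y)\in\cN_r\setminus\cN_{r/\lambda}:\dist(x,\Sigma)\geq10r\}\ll r^{1/d}+r^{-4}\gamma(\rho). $$
\end{lemma}
\begin{proof}
Put $A=r^{-1/d}$. By Lemma \ref{lem:periods}(c),
\begin{equation} \label{eq:separated}
|\eta|\gg\sqrt r\qquad\text{if }\eta\in\Lambda\setminus\{0\}\text{ and }|\eta^*|\ll A.
\end{equation}

\textbf{Step 1:} a large region in a singular leaf.

Fix a zero $p$ and a point $x_0$ at distance $r_0$ from it. Let $L_0$ be the leaf of $z_0=(x_0,\theta x_0)$. Its completion contains a point over $(p,p)$ at distance $r_0$ from $z_0$. By Lemma \ref{lem:finite}, $L_0$ has infinite area and is therefore unbounded. Hence its ball of radius $A-1$ around $z_0$ has area $\gg A$.

Consider a path of length $O(A)$ in $L_0$ from the point over $(p,p)$ to a marked point. One of its projections joins two zeros, so its holonomy $\eta$ lies in $\Lambda$ and satisfies $|\eta^*|\ll A$. Taking differences and using \eqref{eq:separated}, we see that every straight segment between marked points within distance $2A$ of $z_0$ has length $\gg\sqrt r$.

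Let $B$ be the ball of radius $A$ around $z_0$, with the open discs of radius $10r$ around marked points removed. These discs are surrounded by disjoint annuli of greater area, so $|B|\gg A$. Going around the discs along their boundaries, we can join $z_0$ to any point of $B$ by a path of length $O(A)$ which stays at distance at least $10r$ from marked points. Along such a path both coordinates are at distance at least $10r$ from $\Sigma$.

\textbf{Step 2:} copies of this region in $L$.

The part of $L$ to be estimated is a countable union of the connected sets
$$ T_v=\{(x,x+v):\dist(x,\Sigma)\geq10r\},\qquad r/\lambda\leq\max(|v_1|,|v_2|)<r. $$
Fix $v$ with $T_v\subset L$. The map $(x,y)\mapsto(x,y+v)$ sends $B$ injectively onto a set $B_v$ of the same area, and sends the paths from Step 1 to paths in a leaf.

In the planar coordinate centered at $p$, move $x_0$ along a loop which winds once around $-v$, does not wind around $0$, and stays at distance at least $|v|/2$ from both points. This gives a path in $L$ from $(x_0,x_0+v)$ to $(x_0,\theta x_0+v)$. It follows that $B_v\subset L$. Moreover, any $z\in T_v$ can be joined to any $z'\in B_v$ by a path of length $O(A)$ which stays at distance at least $10\varepsilon$ from marked points, where $\varepsilon=r/(20\lambda)$.

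Let $U_v$ be a ball in $L$ around $(x_0,x_0+v)$, of radius $O(A)$, which contains the unit neighborhoods of all these paths. The balls $U_v$ are pairwise disjoint. Indeed, a path of length $O(A)$ from $(x_0,x_0+v)$ to $(x_0,x_0+v')$ expresses $v-v'$ as the difference of holonomies of two loops of length $O(A)$. Since $|v-v'|<3r$, it follows from \eqref{eq:separated} that $v=v'$.

\textbf{Step 3:} comparison of masses.

Put $\beta=|\Phi_\varepsilon\rho-\rho|+|\Psi_\varepsilon\rho-\rho|$, so that $\|\beta\|\leq\gamma(\rho)$. Let $Q(z,s)$ denote the disc in $L$ with center $z$ and radius $s$. We can move $Q(z,\varepsilon)$ rigidly along one of the above paths by $O(A/\varepsilon)$ applications of $\Phi_{\pm\varepsilon}$ and $\Psi_{\pm\varepsilon}$, keeping its center within $2\varepsilon$ of the path. Each application changes its measure by at most $\beta(U_v)$. Hence
$$ \rho(Q(z,\varepsilon))\leq\rho(Q(z',3\varepsilon))+O(A/\varepsilon)\,\beta(U_v)\qquad(z\in T_v,\ z'\in B_v). $$
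The mean of $\rho(Q(z',3\varepsilon))$ over $z'\in B_v$ is $O(\varepsilon^2\rho(U_v)/A)$. Covering $T_v$ by $O(\varepsilon^{-2})$ discs $Q(z,\varepsilon)$, we obtain
$$ \rho(T_v)\ll A^{-1}\rho(U_v)+A\varepsilon^{-3}\beta(U_v). $$
It remains to sum over $v$ and use the disjointness of the balls $U_v$.
\end{proof}

The lemma says nothing about very narrow necks. On integral leaves these are handled by arithmetic, which forces them to open up after logarithmically many steps.

\begin{proof}[Proof of Proposition \ref{prop:B}]
Let $P$ be a plaque in an integral leaf other than the diagonal, and let $\mu_n$ be the image of its normalized area under $F^n$. Constants in this proof may depend on $P$. By (F1) and Lemmas \ref{lem:entropy} and \ref{lem:both}, every limit point of $N^{-1}\sum_{n<N}\mu_n$ is of the form $\alpha\Delta+(1-\alpha)\mm$. We first show that $\alpha=0$.

Apply Lemma \ref{lem:entropy} with $2N$ in place of $N$, and let $s$ be small with $s\geq N^{-1/10}$. The first marginal of $\mu_n$ has density at most $1/|P|$, so the pairs with $\dist(x,\Sigma)<11s$ have mass $O(s^2)$. When $\mu_n$ is replaced by $\rho_n$, all other pairs in $\cN_s\setminus\cN_{s/\lambda}$ are moved into the set considered in Lemma \ref{lem:neck}. Therefore
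\begin{equation} \label{eq:shell}
\frac1N\sum_{n\leq2N}\mu_n(\cN_s\setminus\cN_{s/\lambda})\ll s^{1/d}+s^{-4}\frac{\log N}{\sqrt N}.
\end{equation}
Fix a small $r$, and let $r_N$ be the smallest of the numbers $r,r/\lambda,r/\lambda^2,\dots$ which is at least $N^{-1/10}$. Summing \eqref{eq:shell} over these numbers gives
$$ \frac1N\sum_{n<N}\mu_n(\cN_r\setminus\cN_{r_N})\ll r^{1/d}+N^{-1/10}\log N. $$

Next, let $n<N$ and let $z\in F^nP\cap\cN_{r_N}$ lie in a plaque. The vector $v=v(z)$ differs from the offset of that plaque by the holonomy of a loop of bounded length. By Lemma \ref{lem:plaques}(b) we have $v\in\Lambda$ and $|v^*|\ll N$. Also $v\neq0$, since $P$ is disjoint from the diagonal. Lemma \ref{lem:periods}(c) gives $|v_1|\gg N^{-(d-2)}$. Hence $F^kz\in\cN_{\lambda r_N}\setminus\cN_{r_N}$ for some $1\leq k\ll\log N$. Using \eqref{eq:shell} once more, we get
$$ \frac1N\sum_{n<N}\mu_n(\cN_{r_N})\ll\bigl(N^{-1/(10d)}+N^{-1/10}\log N\bigr)\log N\to0. $$
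As $\cN_r$ is open and $\Delta(\cN_r)=1$, it follows that $\alpha\ll r^{1/d}$ for all small $r$. Thus $\alpha=0$.

We have shown that $\mu_n\to\mm$ in the Ces\`aro sense. Every limit point of the sequence $\mu_n$ is a self-joining. Hence any limit of its empirical distributions is a probability measure on the set of self-joinings with barycenter $\mm$. By (F3) this barycenter is an extreme point, so the distribution is concentrated on it. This means that $\mu_n\to\mm$ along a set of density $1$. Only countably many plaques have offsets in $\Lambda$, and a diagonal argument gives one set $\cJ$ which works for all $P$.

Finally, let $\mu$ be a probability measure with bounded density on $P$. Any limit point of $F^j\mu$ along $\cJ$ is bounded by a multiple of $\mm$. It is $\Phi$-invariant, because
$$ \|\Phi_tF^j\mu-F^j\mu\|=\|\Phi_{t\lambda^{-j}}\mu-\mu\|\to0. $$
By (F3) it equals $\mm$. A general $\mu$ is approximated in norm by convex combinations of such measures.
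\end{proof}

\section{Separation of nearby orbits} \label{sec:separation}

Two nearby orbits are eventually split by a zero. Afterwards they follow a pair of separatrices for a comparable length of time. Such a pair lies in an integral leaf, so Proposition \ref{prop:B} gives information about arbitrary leaves as well.

For $z\in\cN_{r_0}$ with $v_2(z)\neq0$ define the integer $k(z)\geq0$ by
$$ r_0/\lambda\leq\lambda^{k(z)}|v_2(z)|<r_0. $$

\begin{lemma} \label{lem:split}
There are $T_0>0$ and a set $\cJ'\subset\N$ of density $1$ with the following property. If $z\in\cN_{r_0}$ is regular and $k=k(z)\in\cJ'$, then $\Phi_tz\notin\cN_{r_0}$ for a set of $t\in[0,T_0\lambda^k]$ of measure at least $r_0\lambda^k/2$.
\end{lemma}
\begin{proof}
Let $a(t)$ and $b(t)=\theta^{\pm1}a(t)$, where $0<t\leq r_0$, be two consecutive outgoing horizontal separatrices at a zero. The points $\Psi_s(a(t),b(t))$ with $0<s,t<r_0$ form a rectangle in an integral leaf other than the diagonal. We apply Proposition \ref{prop:B} to this rectangle. Together with \eqref{eq:r0} and the vertical contraction, it shows that for all large $k\in\cJ$
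\begin{equation} \label{eq:far}
\dist(f^ka(t),f^kb(t))\geq4r_0\qquad\text{for at least half of all }t\in[0,r_0].
\end{equation}
There are finitely many choices of $a,b$. We let $\cJ'$ be the set of those $k$ for which \eqref{eq:far} holds for all of them.

Now put $z'=F^{-k}z$. Then $z'\in\cN_{r_0}$ and $|v_2(z')|\geq r_0/\lambda$. Slide the segment joining the coordinates of $z'$ horizontally to the right. It sweeps a strip of height at least $r_0/\lambda$. By (F1), applied to the middle line of this strip, it meets a zero $p$ for the first time at some $t_0\leq T_1$, where $T_1$ is a constant. As $z'$ is regular, $p$ is an interior point of the segment. The two halves of the segment lie in the two half-planes adjacent to an incoming separatrix at $p$. They continue to slide along the outgoing separatrices $a,b$ which bound these half-planes, and these are consecutive.

Thus, for $0<t\leq r_0$, the coordinates of $\Phi_{t_0+t}z'$ are joined to $a(t)$ and $b(t)$ by translates of the two halves. The images of these translates under $f^k$ have total length $|v(z)|<2r_0$. For every $t$ as in \eqref{eq:far}, the coordinates of $\Phi_{\lambda^k(t_0+t)}z$ are therefore at distance at least $2r_0$, and so this pair is not in $\cN_{r_0}$. We can take $T_0=T_1+r_0$.
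\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:C}]
Put $\ell=T_0+r_0$. Passing to a subsequence, suppose that the measures \eqref{eq:average} converge to $\Delta$. We omit the index $i$ and write $z_{n,t}=F^n\Phi_tz_i$. Then for every $r\in(0,r_0]$
\begin{equation} \label{eq:assumption}
\frac1N\sum_{n<N}\bigl|\{t\in[0,\ell]:z_{n,t}\notin\cN_r\}\bigr|\to0.
\end{equation}

Fix $t\in[0,r_0]$. The assumption on $z_i$ gives $z_{0,t}\notin\cN_{r_0}$. Divide the set of $n<N$ with $z_{n,t}\in\cN_{r_0}$ into maximal blocks of consecutive integers. At the start of a block we have $|v_2(z_{n,t})|\geq r_0/\lambda$, since otherwise $z_{n-1,t}$ would be in $\cN_{r_0}$ too. Hence along each block $k(z_{n,t})$ takes the values $0,1,2,\dots$ in order. In particular, $k(z_{n,t})\leq n$.

Given $\varepsilon>0$, choose $k_0$ such that for every $k\geq k_0$ at most $\varepsilon k$ of the integers in $[0,k)$ lie outside $\cJ'$. The blocks of length at least $k_0$ then contain at most $\varepsilon N$ indices with $k(z_{n,t})\notin\cJ'$. For the indices in shorter blocks we have $z_{n,t}\notin\cN_r$ with $r=r_0\lambda^{-k_0}$. By \eqref{eq:assumption}, these indices and the indices outside all blocks are negligible on average over $t$. It follows that the sets
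$$ V_n=\{t\in[0,r_0]:z_{n,t}\in\cN_{r_0},\ k(z_{n,t})\in\cJ'\} $$
satisfy $N^{-1}\sum_{n<N}|V_n|\to r_0$.

Let $E_n=\{t\in[0,\ell]:z_{n,t}\notin\cN_{r_0}\}$. If $t\in V_n$ and $k=k(z_{n,t})$, then by Lemma \ref{lem:split} the set $E_n$ fills at least a proportion $r_0/(2T_0)$ of the interval $[t,t+T_0\lambda^{k-n}]\subset[0,\ell]$. The Hardy--Littlewood maximal inequality gives $|E_n|\gg|V_n|$. Averaging over $n$, we obtain a contradiction with \eqref{eq:assumption} for $r=r_0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Avez}
A. Avez, \emph{Th\'eor\`eme de Choquet--Deny pour les groupes \`a croissance non exponentielle}, C. R. Acad. Sci. Paris S\'er. A \textbf{279} (1974), 25--28.

\bibitem{AvilaForni}
A. Avila and G. Forni, \emph{Weak mixing for interval exchange transformations and translation flows}, Ann. of Math. \textbf{165} (2007), 637--664.

\bibitem{BDKY}
I. Benjamini, H. Duminil-Copin, G. Kozma, and A. Yadin, \emph{Disorder, entropy and harmonic functions}, Ann. Probab. \textbf{43} (2015), 2332--2373.

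\bibitem{BBH}
X. Bressaud, A. I. Bufetov, and P. Hubert, \emph{Deviation of ergodic averages for substitution dynamical systems with eigenvalues of modulus 1}, Proc. Lond. Math. Soc. \textbf{109} (2014), 483--522.

\bibitem{BKOR}
H. Bruin, O. Karpel, P. Oprocha, and S. Radinger, \emph{Rigidity and Toeplitz systems}, 2025, arXiv:2502.00917.

\bibitem{BufetovSolomyak}
A. I. Bufetov and B. Solomyak, \emph{On the modulus of continuity for spectral measures in substitution dynamics}, Adv. Math. \textbf{260} (2014), 84--129.

\bibitem{ChaikaEskin}
J. Chaika and A. Eskin, \emph{Self-joinings for 3-IETs}, J. Eur. Math. Soc. \textbf{23} (2021), 2707--2731.

\bibitem{delJunco}
A. del Junco, \emph{A family of counterexamples in ergodic theory}, Israel J. Math. \textbf{44} (1983), 160--188.

\bibitem{FLP}
A. Fathi, F. Laudenbach, and V. Po\'enaru, \emph{Travaux de Thurston sur les surfaces}, Ast\'erisque \textbf{66--67} (1979).

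\bibitem{FHZ}
S. Ferenczi, C. Holton, and L. Q. Zamboni, \emph{Joinings of three-interval exchange transformations}, Ergodic Theory Dynam. Systems \textbf{25} (2005), 483--502.

\bibitem{Fraczek}
K. Fr\k{a}czek, \emph{Density of mild mixing property for vertical flows of Abelian differentials}, Proc. Amer. Math. Soc. \textbf{137} (2009), 4129--4142.

\bibitem{HubertSkripchenko}
P. Hubert and A. Skripchenko, \emph{Rigidity and nonrigidity for interval translation maps}, 2026, arXiv:2611.27528.

\bibitem{Katok}
A. Katok, \emph{Interval exchange transformations and some special flows are not mixing}, Israel J. Math. \textbf{35} (1980), 301--310.

\bibitem{LedrappierYoung}
F. Ledrappier and L.-S. Young, \emph{The metric entropy of diffeomorphisms. I}, Ann. of Math. \textbf{122} (1985), 509--539.

\bibitem{Leininger}
C. J. Leininger, \emph{On groups generated by two positive multi-twists: Teichm\"uller curves and Lehmer's number}, Geom. Topol. \textbf{8} (2004), 1301--1359.

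\bibitem{Marshall}
J. Marshall-Maldonado, \emph{Modulus of continuity for spectral measures of suspension flows over Salem type substitutions}, 2020, arXiv:2009.13607.

\bibitem{MarshallSolomyak}
J. Marshall-Maldonado and B. Solomyak, \emph{Quantitative weak mixing for typical Salem substitution suspension flows}, 2026, arXiv:2601.15035.

\bibitem{McMullen2003}
C. T. McMullen, \emph{Billiards and Teichm\"uller curves on Hilbert modular surfaces}, J. Amer. Math. Soc. \textbf{16} (2003), 857--885.

\bibitem{McMullen2006}
C. T. McMullen, \emph{Prym varieties and Teichm\"uller curves}, Duke Math. J. \textbf{133} (2006), 569--590.

\bibitem{Moller}
M. M\"oller, \emph{Periodic points on Veech surfaces and the Mordell--Weil group over a Teichm\"uller curve}, Invent. Math. \textbf{165} (2006), 633--649.

\bibitem{Ratner}
M. Ratner, \emph{Horocycle flows, joinings and rigidity of products}, Ann. of Math. \textbf{118} (1983), 277--313.

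\bibitem{Robertson}
D. Robertson, \emph{Mild mixing of certain interval-exchange transformations}, Ergodic Theory Dynam. Systems \textbf{39} (2019), 248--256.

\bibitem{Solomyak}
B. Solomyak, \emph{Dynamics of self-similar tilings}, Ergodic Theory Dynam. Systems \textbf{17} (1997), 695--738.

\bibitem{Son}
Y. Son, \emph{Substitutions, tiling dynamical systems and minimal self-joinings}, 2014, arXiv:1402.5672.

\bibitem{Veech1982}
W. A. Veech, \emph{A criterion for a process to be prime}, Monatsh. Math. \textbf{94} (1982), 335--341.

\bibitem{Veech1984}
W. A. Veech, \emph{The metric theory of interval exchange transformations. I. Generic spectral properties}, Amer. J. Math. \textbf{106} (1984), 1331--1359.

\end{thebibliography}

\end{document}
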